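\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=2cm,right=2cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Td}{\mathbb{T}^d}
\newcommand{\vr}{\varrho}
\newcommand{\vm}{\mathbf{m}}
\newcommand{\vu}{\mathbf{u}}
\newcommand{\vw}{\mathbf{w}}
\newcommand{\vpsi}{\boldsymbol{\psi}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bI}{\mathbb{I}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\bW}{\mathbb{W}}
\newcommand{\fR}{\mathfrak{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cS}{\mathcal{S}}
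\newcommand{\cD}{\mathcal{D}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Div}{\operatorname{div}_x}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\D}{\,\mathrm{d}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Ov}[1]{\overline{#1}}

\title{Convergence without compactness:\\ a Lax theorem for the Cauchy problem\\ of isentropic gas dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the isentropic Euler system on the torus in dimension $d=2,3$, with an arbitrary initial datum of finite energy. For $1<\gamma\le 1+2/d$ we prove that every stable and consistent approximation converges strongly in $L^1$ to the set of admissible weak solutions \emph{with exactly that datum}. No subsequence is extracted and no average is taken. Nothing is assumed about compactness, uniqueness, vacuum or pointwise bounds. For every $\gamma>1$ the same holds with the set of dissipative solutions. The result applies to the vanishing viscosity limit and to the finite volume method for which $\mathcal K$-convergence was introduced.
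\end{abstract}

\tableofcontents

\section{Introduction}

By the theorem of Lax and Wendroff \cite{LW}, the limit of a consistent conservative scheme is a weak solution, provided the numerical solutions are bounded and converge almost everywhere. Neither hypothesis is known for the multidimensional Euler system, and computations indicate that the second one fails \cite{FKMT}. Feireisl, Luk\'a\v{c}ov\'a-Medvi\v{d}ov\'a and Mizerov\'a \cite{FLM} proposed $\mathcal K$-convergence as a substitute. They recover strong convergence by making three concessions: a subsequence is extracted, its members are replaced by Ces\`aro averages, and the limit is only a dissipative solution. They also point out that the existence of admissible weak solutions for general data is an open problem. Our goal is to dispense with all three concessions.

\subsection{Convergence to the solution set of an ill-posed problem}

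Admissible weak solutions are in general not unique \cite{DS,CDK}. The natural target of a numerical method is therefore the \emph{set} $\cW$ of all weak solutions with the given datum and non-increasing energy. For $1<\gamma\le1+2/d$, which is the physical range for polytropic gases, we show that
\begin{equation}\label{main}
\text{stability}\ +\ \text{consistency}\quad\Longrightarrow\quad
\dist_{L^1}\big([\vr_n,\vm_n,E_n],\,\cW\big)\to0 .
\end{equation}
Here $\vr_n$, $\vm_n$, $E_n$ are the approximate density, momentum and total energy. Stability is the energy inequality. Consistency means that the error in the fluxes tends to zero in $L^1$. In particular:
\begin{itemize}
\item each numerical solution on a fine mesh is, oscillations included, strongly close to an exact admissible solution of the original Cauchy problem;
\item the same is true for Navier--Stokes flows with small viscosity;
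\item the solution set depends upper semicontinuously on the data in the \emph{strong} topology;
\item as a by-product, $\cW$ is never empty.
\end{itemize}

The earlier convergence results for large data that we know of either produce a generalized limit \cite{FLM,FKMT}, or require a strong solution, or require the weak limit to be a weak solution \cite{FH}. Sz\'ekelyhidi and Wiedemann \cite{SW} showed that measure-valued solutions of the incompressible system are generated by weak solutions, with approximate initial data. The compressible analogue is false in general \cite{CFKW,GW1}, and sufficient conditions are given in \cite{GW2}. By \eqref{main} it is true, with exact data, for all Young measures that come from the approximations considered here.

Existence of admissible compressible solutions is known for a dense set of data, see Chen, Vasseur and Yu \cite{CVY} and Boutros and Markfelder \cite{BM}. Both papers apply convex integration to regularized generalized solutions, in the same range of $\gamma$. For the incompressible system, existence for all data was proved very recently by Demmel and Wiedemann \cite{DW}; see also \cite{CZZ}. Three devices that we use in Sections~\ref{reserve} and~\ref{weak} appear in \cite{DW}: a convex combination with a restarted solution, a mollification whose scale depends on time, and an iteration that removes the top eigenvalue of the Reynolds stress. The closest predecessor of our existence statement is thus \cite{DW}. The main new step is Theorem~\ref{T1}.

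\subsection{General strategy}

The mass--momentum tensor of a gas is divergence-free and positive semidefinite, cf.\ Serre \cite{Se}. A consistency error has no sign and may sit where the energy concentrates. It therefore cannot simply be absorbed into a Reynolds stress. Known truncations of divergence-free tensors, such as \cite{BGS}, are not designed to preserve positivity.

We argue by duality, as Brenier \cite{Br} did for a different purpose. The distance to the convex set of dissipative solutions is a supremum over test functions, and positivity forces the relevant test functions to be monotone in $x$ up to a linear term. We regularize such a function on a variable scale, in the spirit of Lipschitz truncation \cite{AF,Mu,CDM}, but we treat it as a $1$-form. The corresponding operation on tensors preserves positivity, and monotonicity makes the commutator small.

Section~\ref{prel} collects the tools. Section~\ref{euler} introduces solutions and approximations. In Section~\ref{diss} we prove strong convergence to the set of dissipative solutions for every $\gamma>1$. In Section~\ref{weak} we show that weak solutions are strongly dense in that set if $\gamma\le1+2/d$, which gives \eqref{main}. Section~\ref{fv} applies the theory to the finite volume scheme of \cite{FLM}.

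\section{Preliminaries from convex and harmonic analysis}\label{prel}

Let $\Td=\R^d/\mathbb Z^d$, $Q=(0,T)\times\Td$, $X=(t,x)$ and $\nabla=\nabla_{t,x}$. Test fields $\Phi=(\varphi,\vpsi)$ take values in $\R\times\R^d$, and $D\Phi$ is the symmetric part of $\nabla\Phi$. The symbol $\omega$ stands for a smooth radial probability density supported in the unit ball of the relevant dimension.

\subsection{A minimax principle}

We use the following classical form of the minimax theorem.

\begin{Lemma}\label{minimax}
Let $\cX$ be a convex subset of a Hausdorff topological vector space and let $\mathcal Y$ be a convex set. Let $\cL:\cX\times\mathcal Y\to\R$ be convex and lower semicontinuous in the first variable and affine in the second. Suppose that $\cL(\cdot,y_0)$ has compact sublevel sets for some $y_0$. If $\inf\cL(\cdot,y)\le b$ for every $y$, then there is $x\in\cX$ with $\cL(x,y)\le b$ for every $y$.
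\end{Lemma}

\begin{proof}
Let $b'>b$. Suppose the sets $\{\cL(\cdot,y_i)\le b'\}$, $i=0,\dots,k$, have no common point. Separation in $\R^{k+1}$ then gives a convex combination $y$ of the $y_i$ with $\inf\cL(\cdot,y)\ge b'$, a contradiction. We conclude by the finite intersection property.
\end{proof}

\subsection{Fields with integrable symmetric gradient}

We recall the Korn--Poincar\'e inequality, see \cite{ACD}: on a ball or a box, $\|F-R\|_{L^1}\le C\|DF\|_{L^1}$ for some affine map $R$ with skew-symmetric gradient. For $F:\R^{1+d}\to\R^{1+d}$ put
\[
N_sF(X)=\frac1{|B_s|}\int_{B_s(X)}\Big(|DF|+\frac{|F-F_{B_s(X)}|}{s}\Big),
\]
where $F_B$ is the mean over $B$. If $F$ is smooth and compactly supported, then
\begin{equation}\label{weaktype}
\big|\{\sup\nolimits_s N_sF>\Lambda\}\big|\le C\Lambda^{-1}\|DF\|_{L^1}.
\end{equation}
Indeed, let $R$ be the affine map associated with $B_s(X)$ and let $M$ be the Hardy--Littlewood maximal operator. Then $|\nabla R-\omega_s*\nabla F(X)|\le CM|DF|(X)$, so $N_sF\le C(M|DF|+|\omega_s*\nabla F|)$. Since $\Delta F=2\operatorname{div}DF-\nabla\tr DF$, the field $\nabla F$ is a combination of second order Riesz transforms of $DF$. For such a transform $\mathcal T$, the operator $f\mapsto\sup_s|\omega_s*\mathcal Tf|$ is of weak type $(1,1)$, see \cite[Chapter II]{St} or \cite{BC}. This gives \eqref{weaktype}.

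The next lemma provides a length scale on which spatial averages of $\Phi$ are controlled at \emph{every} time.

\begin{Lemma}\label{scale}
Let $I,J$ be compact intervals with $I\subset\operatorname{int}J$. Let $\Phi$ be smooth on $J\times\Td$ with $\|D\Phi\|_{L^1}\le M_0$. There is $C=C(I,J,M_0)$ with the following properties.
\begin{enumerate}
\item[(i)] $\|\Phi-\Ov\Phi\|_{L^1(J\times\Td)}\le C$ for a constant vector $\Ov\Phi$.
\item[(ii)] For $\Lambda\ge C$ there is an open set $O$ with $|O|\le C/\Lambda$. For every small $\delta>0$ there is a smooth function $r>0$ near $I\times\Td$ with
\[
r\le1,\qquad r\le\delta\ \text{ outside }O,\qquad|\nabla r|\le C,\qquad|\nabla^2r|\le C/r .
\]
\item[(iii)] For each $X=(t,x)\in I\times\Td$ there is a constant vector $\Phi_X$ such that, for $0<s\le r=r(X)$ and $k\in C_c^\infty(B_1)$,
\begin{equation}\label{slice}
\Big|\int_{\R^d}\big(\Phi(t,x+sz)-\Phi_X\big)k(z)\D z\Big|\le C\|k\|_{C^1}\,\Lambda\,r\,(r/s)^{d+1}.
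\end{equation}
\end{enumerate}
\end{Lemma}

\begin{proof}
Apply the Korn--Poincar\'e inequality on $J\times(-2,2)^d$. Periodicity bounds the spatial columns of $\nabla R$, and skew-symmetry bounds the remaining one. This gives (i).

Take an open interval $I'\supset I$ with closure in $\operatorname{int}J$, and a small $s_0>0$. Put
\[
O=\{X\in I'\times\Td:\ \sup\nolimits_{s<s_0}N_s\Phi(X)>\Lambda\}.
\]
Applying \eqref{weaktype} to a cut-off of $\Phi-\Ov\Phi$ we get $|O|\le C/\Lambda$. Hence $\dist(\cdot,O^c)\le C\Lambda^{-1/(d+1)}$ for large $\Lambda$. Whitney's construction \cite[Chapter VI]{St} gives a smooth $r$ with the stated derivative bounds and
\[
C^{-1}(\dist(\cdot,O^c)+\delta)\le r\le\dist(\cdot,O^c)+\delta .
\]
This proves (ii).

Let $X\in I\times\Td$. A nearest point of $O^c$ lies in $I'\times\Td$. The cylinder $Z=(t-r,t+r)\times B_r(x)$ is contained in a ball of radius $Cr<s_0$ centred at that point. If $\Phi_X$ is the mean over this ball, then
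\[
\int_Z\big(|D\Phi|+r^{-1}|\Phi-\Phi_X|\big)\le C\Lambda r^{d+1}.
\]
Let $v(\tau)$ be the integral in \eqref{slice} with $t$ replaced by $\tau$. We have $\partial_t\varphi=(D\Phi)_{00}$ and $\partial_t\psi_j=2(D\Phi)_{0j}-\partial_j\varphi$. After moving $\partial_j$ onto $k$, we obtain
\[
\int_{t-r}^{t+r}\Big(|v'|+\frac{|v|}r\Big)\D\tau\le C\|k\|_{C^1}s^{-d}\int_Z\Big(|D\Phi|+\frac{|\Phi-\Phi_X|}{s}\Big)\le C\|k\|_{C^1}\Lambda r(r/s)^{d+1}.
\]
The left-hand side dominates $|v(t)|$.
\end{proof}

\subsection{A change of variables}

Let $\ell=\ell(t,x)$ be of class $C^2$, let $z\in\R^d$, and put $\Psi_z(t,x)=(t,x+\ell(t,x)z)$. For a symmetric matrix-valued measure $\bA$ and a test field $\Phi$, set
\[
\bA^z=(\Psi_z)_\#\big(\nabla\Psi_z\,\bA\,\nabla\Psi_z^T\big),\qquad\Phi^z=\nabla\Psi_z^T\,(\Phi\circ\Psi_z),
\]
where $\#$ denotes the push-forward. The chain rule gives
\begin{equation}\label{pull}
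\int\bA^z:\nabla\Phi=\int\bA:\nabla\Phi^z-\int(z\cdot\vpsi\circ\Psi_z)\ \bA:\nabla^2\ell .
\end{equation}
The map $\bA\mapsto\bA^z$ preserves positive semidefiniteness and does not mix different times.

\section{Isentropic Euler system}\label{euler}

Let $d\in\{2,3\}$. We consider
\begin{equation}\label{E}
\partial_t\vr+\Div\vm=0,\qquad\partial_t\vm+\Div\Big(\frac{\vm\otimes\vm}\vr\Big)+\nabla_xp(\vr)=0,\qquad p(\vr)=a\vr^\gamma,
\end{equation}
with $a>0$ and $\gamma>1$. We write $U=(\vr,\vm)$, $P=p/(\gamma-1)$, and
\[
\cE(U)=\int_{\Td}\Big(\frac{|\vm|^2}{2\vr}+P(\vr)\Big)\D x .
\]
As usual, $|\vm|^2/\vr$ is zero if $U=0$, and infinite if $\vr=0\ne\vm$. The datum $U_0$ is fixed, with $\vr_0\ge0$, $\vr_0\not\equiv0$ and $E_0:=\cE(U_0)<\infty$. The energy controls $U$ in $L^q$ for $q=2\gamma/(\gamma+1)>1$.

\subsection{Weak and dissipative solutions}

Let $\cX$ be the set of quadruples $A=(\vr,\vm,\bK,\Pi)$ such that $\vr\ge0$ and $\vm$ belong to $L^1(Q)$, while $\bK$ (symmetric) and $\Pi$ are finite measures on $\Ov Q$ with
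\[
\begin{pmatrix}\vr&\vm^T\\\vm&\bK\end{pmatrix}\ge0,\qquad\Pi\ge P(\vr).
\]
The first condition says that $\bK\ge\vm\otimes\vm/\vr$. The set $\cX$ is convex. We equip it with the weak-$(*)$ topology of measures and put
\[
\bA=\begin{pmatrix}\vr&\vm^T\\\vm&\bK+(\gamma-1)\Pi\,\bI\end{pmatrix},\qquad\langle A,\Phi\rangle=\int_{\Ov Q}\bA:\nabla\Phi,\qquad e(A)=\tfrac12\tr\bK+\Pi .
\]
We say that $A$ has \emph{energy at most} $E=E(t)$ if the time marginal of $e(A)$ is at most $E\D t$. For bounded $E$, let $\cS(E)$ be the set of $A\in\cX$ with energy at most $E$ that satisfy
\begin{equation}\label{eq}
\langle A,\Phi\rangle+\int_{\Td}U_0\cdot\Phi(0)\D x=0
\end{equation}
for all smooth $\Phi$ vanishing near $t=T$. For such $A$, the function $U$ is weakly continuous on $[0,T]$ with values in $L^q$, and $U(0)=U_0$.

\begin{Definition}[Solution sets]
Let $E\le E_0$ be non-increasing. The triple $[\vr,\vm,E]$ is a \emph{dissipative solution} if $(\vr,\vm,\bK,\Pi)\in\cS(E)$ for some $\bK,\Pi$. It is an \emph{admissible weak solution} if this holds with $\bK=\vm\otimes\vm/\vr$ and $\Pi=P(\vr)$, and moreover $E(t)=\cE(U(t))$ for a.a.\ $t$. The two sets are denoted by $\cD$ and $\cW$. Distances are measured in $L^1(Q;\R^{1+d})\times L^1(0,T)$.
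\end{Definition}

Adding a function of $t$ to $\Pi$ turns the energy bound into an equality. Hence $\cD$ consists of the dissipative solutions of \cite{BFH,FLM}, in the form explained in \cite[Section 6]{FLM}. We use one known fact about them, see Breit, Feireisl and Hofmanov\'a \cite{BFH}: \emph{a dissipative solution exists for every datum of finite energy and every $\gamma>1$.}

\subsection{Stable and consistent approximations}

\begin{Definition}\label{approx}
A sequence $[\vr_n,\vm_n,E_n]$ is a \emph{stable and consistent approximation} if there are $A_n=(\vr_n,\vm_n,\bK_n,\Pi_n)\in\cX$ with the following properties.
\begin{itemize}
\item \textbf{Stability.} $A_n$ has energy at most $E_n$, the function $E_n$ is non-increasing, and $\limsup E_n(0)\le E_0$.
\item \textbf{Consistency.} For all smooth $\Phi$ vanishing near $t=T$,
\begin{equation}\label{cons}
\langle A_n,\Phi\rangle+\int_{\Td}U_{0,n}\cdot\Phi(0)\D x=\int_Q\mathbb G_n:\nabla_x\Phi ,
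\end{equation}
where $\|\mathbb G_n\|_{L^1(Q)}\to0$ and $U_{0,n}\to U_0$ weakly in $L^1(\Td)$.
\end{itemize}
\end{Definition}

The basic case is $\bK_n=\vm_n\otimes\vm_n/\vr_n$, $\Pi_n=P(\vr_n)$. Condition \eqref{cons} is stronger than consistency in the sense of distributions. We verify it for the scheme of \cite{FLM} in Section~\ref{fv}.

\subsection{Critical time and energy reserve}\label{reserve}

For $A\in\cS(E_0)$ define the \emph{critical time}
\[
t_*=\inf\big(\{t\in[0,T):\ \cE(U(t))<E_0\}\cup\{T\}\big).
\]
On $(0,t_*)$ the whole energy is carried by $U$. Thus $\bK=\vm\otimes\vm/\vr$ and $\Pi=P(\vr)$ there, and $U$ solves \eqref{E} with energy $E_0$.

Suppose that $t_*<T$. A \emph{reserve} is a bounded non-decreasing function $g$ that vanishes on $[0,t_*]$ and is positive on $(t_*,T]$. An element of $\cX$ is \emph{regular} if, for every compact $J\subset(t_*,T)$, its components and all their $x$-derivatives are bounded on $J\times\Td$, and
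\[
\vr\ge c,\qquad\bK-\vm\otimes\vm/\vr\ge c\,\bI,\qquad\Pi-P(\vr)\ge c\quad\text{on }J\times\Td\text{ for some }c=c(J)>0 .
\]

\begin{Lemma}\label{smooth}
Let $g$ be a reserve, $A'\in\cS(E-2g)$ and $\ep>0$. There is a regular $\widetilde A\in\cS(E-g)$ that equals $A'$ for $t<t_*$ and satisfies $\|\widetilde U-U'\|_{L^1(Q)}<\ep$.
\end{Lemma}

\begin{proof}
Define $s$ by $s''(t)=\kappa\int_0^tg$ and $s(0)=s'(0)=0$, with $\kappa>0$ small. Then $s$ vanishes on $[0,t_*]$, is positive afterwards, and $(s')^2+ss''\le C\kappa^2g$.

Apply the transformation in \eqref{pull} with $\ell=s(t)$. It translates $\Pi'$ and acts on $(\vr',\vm',\bK')$ as a Galilean boost with velocity $s'z$, so it preserves $\cX$. Average over a standard Gaussian vector $z$ and call the result $\widetilde A$. Gaussian integration by parts turns the last integral in \eqref{pull} into $\int ss''\,\widetilde\vr\,\Div\vpsi$. Hence \eqref{eq} holds once we add $ss''\widetilde\vr\,\bI\ge0$ to $\widetilde\bK$.

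The energy has increased by $\frac d2((s')^2+ss'')\int\vr_0$, which is at most $g/2$ for small $\kappa$. For $t>t_*$ all components are convolutions with smooth kernels, and $\widetilde\vr$ is locally bounded below. Adding $\frac g{2d}\bI$ to $\widetilde\bK$ and $g/4$ to $\widetilde\Pi$ gives the strict inequalities at the further cost $g/2$. Finally, $\widetilde U\to U'$ in $L^1(Q)$ as $\kappa\to0$.
\end{proof}

\begin{Lemma}\label{slater}
Let $A\in\cS(E_0)$ and $t_*<T$. There are a reserve $g$ and a regular $B\in\cS(E_0-g)$ that equals $A$ for $t<t_*$.
\end{Lemma}

\begin{proof}
Choose $t_k\in[t_*,T)$ with $t_k\to t_*$ and $e_k:=\cE(U(t_k))<E_0$. Let $B^k$ equal $A$ before $t_k$ and continue as a dissipative solution with datum $U(t_k)$ and energy at most $e_k$. Then
\[
\sum_{k\ge1}2^{-k}B^k\in\cS(E_0-2g),\qquad2g(t)=\sum_{t_k<t}2^{-k}(E_0-e_k).
\]
Now apply Lemma~\ref{smooth}.
\end{proof}

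We use these objects as follows. Let $A\in\cS(E)$ with $E\le E_0$ non-increasing and $t_*<T$. Extend $E$ by $E_0$ to negative times. For $\theta\in(0,1/2)$ put
\begin{equation}\label{bar}
\widetilde E(t)=\frac1\theta\int_{t-\theta}^tE,\qquad\Ov E=(1-\theta)\widetilde E+\theta E_0,\qquad\Ov A=(1-\theta)A+\theta B .
\end{equation}
The function $\Ov E$ is continuous and non-increasing, satisfies $E\le\Ov E\le E_0$, and equals $E_0$ on $[0,t_*]$. Moreover,
\begin{equation}\label{bar2}
\Ov A\in\cS(\Ov E-\theta g),\qquad\|\Ov E-E\|_{L^1}+\|\Ov U-U\|_{L^1}\le C_0\theta .
\end{equation}
Here and below, $C_0$ depends only on the data and on $T$.

\section{Strong convergence to the set of dissipative solutions}\label{diss}

\begin{Theorem}\label{T1}
Let $\gamma>1$. Every stable and consistent approximation satisfies
\[
\dist\big([\vr_n,\vm_n,E_n],\cD\big)\to0 .
\]
\end{Theorem}

\begin{proof}
It suffices to prove the claim along a subsequence of any given subsequence. We may therefore assume that $A_n\to A$ weakly-$(*)$ and, by Helly's theorem, that $E_n\to E$ pointwise. Then $A\in\cS(E)$ and $E\le E_0$. By \eqref{cons},
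\[
\|U_n(t)-U_n(t')\|_{(C^1)^*}\le C|t-t'|+C\|\mathbb G_n\|_{L^1}.
\]
The Arzel\`a--Ascoli argument gives
\begin{equation}\label{epsn}
\ep_n:=\|\mathbb G_n\|_{L^1}+\sup_t\|U_n(t)-U(t)\|_{(C^1(\Td))^*}\to0 .
\end{equation}

On $(0,t_*)$ we have $\limsup\cE(U_n(t))\le E_0=\cE(U(t))$. The energy density is strictly convex on its domain, so $U_n\to U$ in $L^1((0,t_*)\times\Td)$. This proves the theorem if $t_*=T$. From now on $t_*<T$. Fix $\theta$ and use the notation \eqref{bar}.

\medskip
\noindent\textbf{Step 1: Gluing.}
Choose $\chi,\zeta\in C_c^\infty(t_*,T)$ with values in $[0,1]$ such that $\int_{t_*}^T(1-\chi)\le\theta$ and $\zeta=1$ on $\supp\chi$. Choose compact intervals with $\supp\zeta\subset I\subset\operatorname{int}J$ and $J\subset(t_*,T)$. Set
\[
A'_n=\Ov A+(1-\theta)\chi\,(A_n-A)=(1-\theta)\big(\chi A_n+(1-\chi)A\big)+\theta B\in\cX .
\]
There is $c>0$ such that, for large $n$,
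\begin{equation}\label{slack}
\begin{gathered}
\|U_n'-U_n\|_{L^1}\le C_0\theta,\qquad A'_n\text{ has energy at most }\Ov E-c1_J,\\
\Pi_n'\ge(1+c)P(\vr_n')\quad\text{on }J\times\Td .
\end{gathered}
\end{equation}
The first assertion follows from the strong convergence before $t_*$. The second holds because $g$ is bounded below on $J$ and, by monotonicity, $E_n\le\widetilde E+o(1)$ uniformly. For the third, consider
\[
\frac{(1-\theta)P(y)+\theta\Pi_B}{P((1-\theta)y+\theta\vr_B)},\qquad y\ge0 .
\]
Since $B$ is regular, this quotient is uniformly larger than $1$ for bounded $y$. It tends to $(1-\theta)^{1-\gamma}>1$ as $y\to\infty$.

\medskip
\noindent\textbf{Step 2: Duality.}
Let $\Phi$ be smooth and vanish near $t=T$, and let $\lambda\in C[0,T]$ be non-negative. For $\widehat A\in\cX$ put
\[
\cL(\widehat A;\Phi,\lambda)=\|\widehat U-U_n\|_{L^1}+\langle\widehat A,\Phi\rangle+\int_{\Td}U_0\cdot\Phi(0)+\int_{\Ov Q}\lambda\D e(\widehat A)-\int_0^T\lambda\Ov E\D t .
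\]
The sublevel sets of $\cL(\cdot\,;0,1)$ are compact. We shall prove that, for all large $n$,
\begin{equation}\label{claim}
\inf_{\cX}\cL(\cdot\,;\Phi,\lambda)\le(C_0+1)\theta\quad\text{for every }(\Phi,\lambda).
\end{equation}
Lemma~\ref{minimax} then gives one $\widehat A$ that satisfies this bound for all $(\Phi,\lambda)$. Necessarily $\widehat A\in\cS(\Ov E)$ and $\|\widehat U-U_n\|_{L^1}\le(C_0+1)\theta$. Thus $[\widehat\vr,\widehat\vm,\Ov E]\in\cD$, and the theorem follows from \eqref{bar2}, since $\theta$ is arbitrary.

Below, $C$ may depend on $\theta$ and on the objects of Step 1. It does not depend on $n$, $\Phi$, $\lambda$, or on the parameters $\Lambda,\eta,\delta$ introduced later.

\medskip
\noindent\textbf{Step 3: Bounds on the multipliers.}
Fix $(\Phi,\lambda)$. We may assume that $\cL(\cdot\,;\Phi,\lambda)\ge0$ on $\cX$, as otherwise \eqref{claim} is trivial. We may add to $\widehat\bK$ an arbitrarily large Dirac mass times $\xi\otimes\xi$. Therefore
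\begin{equation}\label{mono}
\xi\cdot\nabla_x\vpsi(t,x)\,\xi\ge-\tfrac12\lambda(t)|\xi|^2\quad\text{for all }t,x,\xi .
\end{equation}

Next, add the symmetric matrix $-c_11_JD\Phi/|D\Phi|$ (zero where $D\Phi=0$) to the block $(\vr,\vm,\bK)$ of $\Ov A$. Since $B$ is regular, for a small fixed $c_1>0$ the result lies in $\cX$ and has energy at most $\Ov E-c_11_J$. As $\Ov A$ satisfies \eqref{eq}, non-negativity of $\cL$ gives
\begin{equation}\label{mult}
\int_{J\times\Td}|D\Phi|+\int_J\lambda\le C .
\end{equation}

\medskip
\noindent\textbf{Step 4: A competitor adapted to $\Phi$.}
Take $O$ and $r$ from Lemma~\ref{scale}, with parameters $\Lambda$ and $\delta$. For a small $\eta>0$ put $\ell=\eta\,\zeta(t)\,r(t,x)$. Then
\begin{equation}\label{ell}
0\le\ell\le r,\qquad|\nabla\ell|\le C\eta,\qquad|\nabla^2\ell|\le C\eta/r .
\end{equation}
For $|z|\le1$ the map $\Psi_z$ is a diffeomorphism, equal to the identity for $t\notin I$.

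We define $A^z\in\cX$ whose tensor is $(\bA_n')^z$. The block $(\vr_n',\vm_n',\bK_n')$ is transformed as in \eqref{pull} and stays positive semidefinite. The tensor $\Pi_n'\bI$ becomes $(\Psi_z)_\#(\Pi_n'\mathbb J\mathbb J^T)$, where $\mathbb J=\bI+z\otimes\nabla_x\ell$ and $\mathbb J\mathbb J^T\ge(1-C\eta1_J)\bI$. We put
\[
\Pi^z=(1-C\eta1_J)(\Psi_z)_\#\Pi_n'
\]
and add $\gamma-1$ times the non-negative remainder to $\bK^z$. Since $\vr^z\circ\Psi_z=\vr_n'/\det\mathbb J$, the last assertion of \eqref{slack} gives $\Pi^z\ge P(\vr^z)$ for small $\eta$.

At each time the energy grows by at most $C\eta1_J$. Hence, for small $\eta$,
\[
\widehat A=\int A^z\omega(z)\D z\in\cX\quad\text{has energy at most }\Ov E .
\]
For $f\in L^q(Q)$ a change of variables gives
\[
\|(\Psi_z)_\#f-f\|_{L^1}\le C\eta\|f\|_{L^1}+C|O|^{1-1/q}\|f\|_{L^q}+\int_{Q\setminus O}|f-f\circ\Psi_z| .
\]
Outside $O$ we have $|\Psi_z(X)-X|\le\delta$, so the last term tends to zero with $\delta$. We choose $\delta$, depending on $n$, so small that
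\begin{equation}\label{close}
\|\widehat U-U_n'\|_{L^1}\le C\big(\eta+\Lambda^{1/q-1}\big).
\end{equation}

\medskip
\noindent\textbf{Step 5: The commutator.}
Define
\[
\Phi_s(t,x)=\int\Phi(t,x+sz)\omega(z)\D z,\qquad y_s(t,x)=\int z\cdot\vpsi(t,x+sz)\omega(z)\D z .
\]
Averaging \eqref{pull} over $z$, we get
\begin{equation}\label{flat}
\langle\widehat A,\Phi\rangle=\langle A_n',\Phi^\flat\rangle-\int y_\ell\ \bA_n':\nabla^2\ell,\qquad\Phi^\flat=\Phi_\ell+y_\ell\nabla\ell .
\end{equation}
The key observation is that $s\mapsto y_s$ is almost monotone. Indeed, $y_0=0$, and \eqref{mono} gives $\partial_sy_s\ge-\lambda(t)/2$. Since $0\le\ell\le r$,
\[
-\tfrac12\lambda r\le y_\ell\le y_r+\tfrac12\lambda r .
\]
By \eqref{slice} with $s=r$, we have $|y_r|\le C\Lambda r$. Thus $|y_\ell|\le Cr(\Lambda+\lambda(t))$, with no negative power of $\eta$. The total variation of $\bA_n'(t)$ is bounded uniformly in $t$ and $n$. Consequently, \eqref{ell} and \eqref{mult} yield
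\begin{equation}\label{comm}
\Big|\int y_\ell\ \bA_n':\nabla^2\ell\Big|\le C\eta\int_J(\Lambda+\lambda)\D t\le C\eta\Lambda .
\end{equation}

\medskip
\noindent\textbf{Step 6: The consistency error.}
For $t\in\supp\chi$ we have $\ell=\eta r$. Derivatives of $\Phi_s$ and $y_s$ with respect to $x$ and $s$ can be moved onto the kernel. They are then $s^{-1}$ times integrals of the type \eqref{slice}. Together with \eqref{ell}, this gives
\[
|\nabla_x\Phi^\flat|\le C(\eta,\Lambda)\quad\text{on }\supp\chi\times\Td .
\]
Since $\int z\omega=0$, Lemma~\ref{scale}(i) also gives $\|\Phi^\flat-\Ov\Phi\|_{L^1(\supp\chi\times\Td)}\le C$. Hence
\[
\int_{\supp\chi}\|\Phi^\flat(t)-\Ov\Phi\|_{C^1(\Td)}\D t\le C(\eta,\Lambda).
\]

The field $\Phi^\flat$ is smooth and equals $\Phi$ near $t=0$ and $t=T$. Test the equation for $\Ov A$ with $\Phi^\flat$, and the equations for $A_n$ and $A$ with $\chi(\Phi^\flat-\Ov\Phi)$. We obtain
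\[
\langle A_n',\Phi^\flat\rangle+\int_{\Td}U_0\cdot\Phi(0)=(1-\theta)\int_Q\Big(\chi\,\mathbb G_n:\nabla_x\Phi^\flat-\chi'(U_n-U)\cdot(\Phi^\flat-\Ov\Phi)\Big).
\]
By \eqref{epsn}, the right-hand side is at most $C(\eta,\Lambda)\ep_n$.

The terms of $\cL(\widehat A;\Phi,\lambda)$ that contain $\lambda$ have a non-positive sum. Combining \eqref{slack} with \eqref{close}--\eqref{comm}, we arrive at
\[
\cL(\widehat A;\Phi,\lambda)\le C_0\theta+C\big(\Lambda^{1/q-1}+\eta\Lambda\big)+C(\eta,\Lambda)\ep_n .
\]
Choose first $\Lambda$ large, then $\eta$ small, and finally $n$ large. None of these choices depends on $(\Phi,\lambda)$. This proves \eqref{claim}.
\end{proof}

\section{Strong convergence to the set of weak solutions}\label{weak}

In this section $1<\gamma\le1+2/d$. We show that $\cW$ is dense in $\cD$ in the strong topology. The method is convex integration \cite{DS}, with an iteration of the type used in \cite{DW}. Concentrated profiles, as in \cite{BV}, keep the perturbations small in $L^1$.

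\subsection{Removing the Reynolds stress}

Put $Q_*=(t_*,T)\times\Td$. A \emph{strict subsolution} is a triple $(\vr,\vm,\fR)$ on $Q_*$ such that $\vr>0$ and $\vm$ are smooth, $\fR$ is continuous, integrable and positive definite, and
\begin{equation}\label{sub}
\partial_t\vr+\Div\vm=0,\qquad\partial_t\vm+\Div\Big(\frac{\vm\otimes\vm}\vr+p(\vr)\bI+\fR\Big)=0 .
\end{equation}
Its energy is the function $t\mapsto\cE(U(t))+\frac12\int_{\Td}\tr\fR(t)$.

\begin{Lemma}\label{wave}
Let $(\vr,\vm,\fR)$ be a strict subsolution and let $\ep>0$. There is a strict subsolution $(\vr,\vm+\vw,\fR')$ with the same energy, which differs from the given one only on a compact time interval, such that
\[
\|\vw\|_{L^1}\le\ep,\qquad\int_{Q_*}\frac{|\vw|^2}\vr\le\int_{Q_*}\tr\fR,\qquad\int_{Q_*}\tr\fR'\le\Big(1-\frac1{4d}\Big)\int_{Q_*}\tr\fR .
\]
\end{Lemma}

\begin{proof}
Choose a compact interval $J\subset(t_*,T)$ that carries at least $3/4$ of $\int\tr\fR$. Choose a smooth $1$-periodic function $H$ such that $f=H'$ has $\int_0^1f^2=1$ and $\int_0^1|f|$ small. Then divide $J\times\Td$ into small boxes.

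In each box, let $\vr_c$, $\vu_c$, $\fR_c$ be the values of $\vr$, $\vu=\vm/\vr$, $\fR$ at the centre. Let $\sigma\ge\tr\fR_c/d$ be the largest eigenvalue of $\fR_c$, with unit eigenvector $\xi$, and let $k\perp\xi$ be a unit vector. Let $0\le\vartheta\le1$ be a smooth cut-off supported in the box and equal to $1$ on most of it. With $\phi=Nk\cdot(x-\vu_ct)$ and $b=(\vr_c\sigma/2)^{1/2}$, define
\begin{align*}
\vw&=N^{-1}\Div\big[b\,\vartheta H(\phi)(\xi\otimes k-k\otimes\xi)\big]=b\,\vartheta f(\phi)\,\xi+O(N^{-1}),\\
\bV_0&=\vu_c\otimes\vw+\vw\otimes\vu_c+\tfrac\sigma2\vartheta^2\big(f(\phi)^2-1\big)\xi\otimes\xi ,
\end{align*}
and sum over the boxes. Then $\Div\vw=0$, and $\vw$ has zero spatial mean.

The phase $\phi$ is annihilated by $\partial_t+\vu_c\cdot\nabla_x$ and by $\xi\cdot\nabla_x$. Hence in each box
\[
\mathbf h:=\partial_t\vw+\Div\bV_0=b\,(\partial_t\vartheta+\vu_c\cdot\nabla_x\vartheta)f(\phi)\xi+\tfrac\sigma2(\xi\cdot\nabla_x\vartheta^2)\big(f(\phi)^2-1\big)\xi+O(N^{-1}).
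\]
Thus $\mathbf h$ is bounded and has zero spatial mean. It tends weakly to zero as $N\to\infty$, uniformly in $t$.

Solve $\Delta_x\mathbf v=\mathbf h$ and put $\bV_1=\nabla_x\mathbf v+\nabla_x\mathbf v^T-(\Div\mathbf v)\bI$. Then $\Div\bV_1=\mathbf h$. The map $\mathbf h\mapsto\bV_1$ is compact from $L^\infty(\Td)$ to $C(\Td)$, so $\bV_1\to0$ uniformly. Also $\int_{\Td}\tr\bV_0\to0$ uniformly in $t$. Set
\[
\bV=\bV_0-\bV_1-\frac1d\Big(\int_{\Td}\tr\bV_0\Big)\bI,\qquad\fR'=\fR+\bV-\frac{(\vm+\vw)\otimes(\vm+\vw)-\vm\otimes\vm}\vr .
\]
Then \eqref{sub} holds for the new triple. The energy is unchanged because $\int_{\Td}\tr\bV=0$.

In each box we have, uniformly as $N\to\infty$,
\[
\fR'=\fR-\tfrac\sigma2\vartheta^2\xi\otimes\xi+(\vu_c-\vu)\otimes\vw+\vw\otimes(\vu_c-\vu)+\Big(\frac1{\vr_c}-\frac1\vr\Big)\vw\otimes\vw+o(1).
\]
Once $f$ is fixed, the terms containing $\vw$ are uniformly small if the boxes are small. Since $\sigma\xi\otimes\xi\le\fR_c$, the matrix $\fR'$ is positive definite. The trace removed is, up to a small error, at least $\frac1{2d}\int_{J\times\Td}\tr\fR$. Finally, $\int|\vw|^2/\vr$ is close to $\sum\int\frac\sigma2\vartheta^2$, and $\|\vw\|_{L^1}\le C_J\int_0^1|f|+o(1)$. The three estimates follow.
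\end{proof}

\begin{Proposition}\label{dense}
If $1<\gamma\le1+2/d$, then $\cW$ is dense in $\cD$.
\end{Proposition}

\begin{proof}
Let $[\vr,\vm,E]\in\cD$, with associated $A\in\cS(E)$. If $t_*=T$, the triple belongs to $\cW$. Otherwise, apply Lemma~\ref{smooth} to $\Ov A$ from \eqref{bar}. We get a regular element of $\cS(\Ov E-\theta g/2)$ that equals $A$ before $t_*$ and whose density and momentum are within $(C_0+1)\theta$ of $U$. We denote it again by $(\vr,\vm,\bK,\Pi)$.

\medskip
\noindent\textbf{Step 1: The stress.}
Put
\[
\fR=\bK-\frac{\vm\otimes\vm}\vr+(\gamma-1)(\Pi-P(\vr))\bI .
\]
Then \eqref{sub} holds, and $\fR$ is locally uniformly positive definite on $Q_*$. Since $d(\gamma-1)/2\le1$,
\[
\cE(U)+\tfrac12\int_{\Td}\tr\fR\le\Ov E-\theta g/2 .
\]
This is the only place where the restriction on $\gamma$ is used.

\medskip
\noindent\textbf{Step 2: Smoothing in time.}
Let $\mathbb M=\bK+(\gamma-1)\Pi\bI$, fix $t_1\in(t_*,T)$, and put $\bW(t)=\int_{t_1}^t(t-\tau)\mathbb M(\tau)\D\tau$. Then $\bW$ is $C^1$ in time with values in $C^\infty(\Td)$, and
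\begin{equation}\label{pot}
\vr=\vr(t_1)-(t-t_1)\Div\vm(t_1)+\Div\Div\bW,\qquad\vm=\vm(t_1)-\Div\partial_t\bW,\qquad\mathbb M=\partial_t^2\bW .
\end{equation}
Let $\{\chi_j\}$ be a locally finite smooth partition of unity on $(t_*,T)$. Replace $\bW$ in \eqref{pot} by $\sum_j\chi_j(\omega_{\delta_j}*_t\bW)$. The new fields $\vr',\vm',\mathbb M'$ are smooth and satisfy the same linear conservation laws. Put $\fR'=\mathbb M'-\vm'\otimes\vm'/\vr'-p(\vr')\bI$.

Recall that $U$ is continuous on $Q_*$ and that $\sum\chi_j'=0$. Given any positive continuous function $\ep(t)$, we can therefore choose the $\delta_j$ so that
\[
|U'-U|+\Big|\fR'-\sum_j\chi_j(\omega_{\delta_j}*_t\fR)\Big|\le\ep(t).
\]
The function $\Ov E$ is continuous and $g$ is locally bounded below. Hence, for small $\ep(t)$ and $\delta_j$, the triple $(\vr',\vm',\fR')$ is a strict subsolution with energy below $\Ov E$. We add a multiple of $\bI$, depending only on $t$, to make the energy equal to $\Ov E$.

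We also require that $\ep(t)\le\theta$ and that $\ep(t)\to0$ as $t\to t_*$. Then this subsolution, extended by $(U,0)$ to $t<t_*$, satisfies \eqref{sub} weakly on $[0,T)$ with datum $U_0$.

\medskip
\noindent\textbf{Step 3: Iteration.}
Apply Lemma~\ref{wave} repeatedly, with $\ep=2^{-j}\theta$ at step $j$. The stresses tend to zero in $L^1$ at a geometric rate. Consequently the momenta, divided by $\sqrt{\vr'}$, converge in $L^2(Q_*)$. The limit is a weak solution of \eqref{E} with datum $U_0$. Its energy equals $\Ov E(t)$ for a.a.\ $t$, so it belongs to $\cW$. By \eqref{bar2}, its distance from the given triple is at most a constant multiple of $\theta$.
\end{proof}

\subsection{The nonlinear Lax theorem}

Theorem~\ref{T1} and Proposition~\ref{dense} give the main result.

\begin{Theorem}\label{T2}
Let $d\in\{2,3\}$ and $1<\gamma\le1+2/d$, and let $U_0$ be any datum of finite energy. Let $[\vr_n,\vm_n,E_n]$ be a stable and consistent approximation. Then there are admissible weak solutions $[\widetilde\vr_n,\widetilde\vm_n,\widetilde E_n]$, all with the initial datum $U_0$, such that
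\[
\|\vr_n-\widetilde\vr_n\|_{L^1(Q)}+\|\vm_n-\widetilde\vm_n\|_{L^1(Q)}+\|E_n-\widetilde E_n\|_{L^1(0,T)}\to0 .
\]
\end{Theorem}

\begin{Corollary}\label{cor}
Let $d$, $\gamma$ and $U_0$ be as in Theorem~\ref{T2}.
\begin{enumerate}
\item[(a)] \textbf{Existence.} There is a weak solution on $[0,\infty)$ with datum $U_0$ and non-increasing energy at most $E_0$.
\item[(b)] \textbf{Stability.} Let $U_{0,n}\to U_0$ weakly in $L^1$, with $\cE(U_{0,n})\to E_0$. Then the distance from any admissible weak solutions with data $U_{0,n}$ to $\cW$ tends to zero.
\item[(c)] \textbf{Inviscid limit.} Let $U_n$ be finite energy weak solutions of the isentropic Navier--Stokes system with data as in (b) and viscous stress $\nu_n\mathbb S(\nabla_x\vu_n)$, where $\mathbb S$ is a fixed Newtonian law and $\nu_n\to0$. Then $\|U_n-\widetilde U_n\|_{L^1(Q)}\to0$ for some admissible weak Euler solutions $\widetilde U_n$ with datum $U_0$.
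\item[(d)] \textbf{Young measures.} Every Young measure generated by a stable and consistent approximation is generated by admissible weak solutions with datum $U_0$.
\item[(e)] \textbf{Equivalence.} All stable and consistent approximations $U_n$ converge in $L^1(Q)$ if and only if the admissible weak solution is unique. If one of them fails to converge, there are infinitely many admissible weak solutions.
\end{enumerate}
\end{Corollary}

\begin{proof}
(a) We have $\cD\ne\emptyset$, so $\cW\ne\emptyset$. By lower semicontinuity $\cE(U(T))\le E(T-)$, and the construction can be repeated from time $T$.

(b) Take $\mathbb G_n=0$ in \eqref{cons}.

(c) The energy inequality gives $\|\nu_n\mathbb S\|_{L^2}^2\le C\nu_n^2\int_Q\mathbb S:\nabla_x\vu_n\le C\nu_n$. Take $E_n\equiv\cE(U_{0,n})$.

(d) Sequences at vanishing $L^1$ distance generate the same Young measure.

(e) Uniqueness implies convergence by Theorem~\ref{T2}. If there are two solutions, alternating between them gives a divergent approximation. In that case the closure of $\cW$ contains a segment, because $\cD$ is convex. Hence $\cW$ is infinite.
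\end{proof}

The Navier--Stokes solutions in (c) exist for $\gamma>d/2$ by \cite{FNP}, and on $\mathbb T^3$ for $\gamma>4/3$ by \cite{HPZ}.

\begin{Remark}
Suppose that the $U_n$ take values in a fixed compact subset of $\{\vr>0\}$ and that $E_n=\cE(U_n)$. Then Theorem~\ref{T2} holds in the energy norm as well. Indeed, the time integral of the relative energy of $\widetilde U_n$ with respect to $U_n$ is at most $\|\widetilde E_n-E_n\|_{L^1}+C\|\widetilde U_n-U_n\|_{L^1}$.
\end{Remark}

\section{Finite volume scheme for the isentropic Euler system}\label{fv}

We now apply the theory to the method of \cite[Section 5]{FLM}. As in that paper, we assume $1<\gamma<2$.

\subsection{Numerical scheme}

The mesh is Cartesian, with sides $h_i\approx h$, and $\Delta t\approx h$. Discrete functions are constant on cells and on the intervals $[t_k,t_{k+1})$, $t_k=k\Delta t$. For a fixed direction $i$, write
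\[
f^+=f(\cdot+h_ie_i),\qquad\delta_if=f^+-f,\qquad\Ov f=\tfrac12(f+f^+).
\]
Write also $\delta_tf^k=f^k-f^{k-1}$. With $\vm=\vr\vu$, the scheme reads
\begin{equation}\label{scheme}
\frac{\delta_tU^k}{\Delta t}+\sum_{i=1}^d\frac{\mathcal F_i^k-\mathcal F_i^k(\cdot-h_ie_i)}{h_i}=0,\qquad\mathcal F_i=\Big(F_i[\vr],\ F_i[\vm]+\Ov{p(\vr)}e_i-h^\beta\delta_i\vu\Big),
\end{equation}
where
\[
F_i[f]=\Ov f\,\Ov{u_i}-\big(h^\alpha+\tfrac12|\Ov{u_i}|\big)\delta_if,\qquad0<\alpha<1,\quad\beta>-1 .
\]
The discrete data satisfy $\vr_h^0>0$, $U_h^0\to U_0$ weakly in $L^1$, and $\limsup\cE(U_h^0)\le E_0$. The cell averages of $(\vr_0+h,\vm_0)$ are an example.

\subsection{Stability}

We quote the following from \cite[Section 5.3]{FLM}, see also \cite{FLMS}. The scheme has a solution $U_h$ with positive density, and $E_h=\cE(U_h)$ is non-increasing. The discrete energy balance gives
\begin{equation}\label{dissip}
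\begin{aligned}
&\iint\Big(h^{\alpha-1}\Ov\vr\,|\delta_i\vu|^2+h^{\beta-1}|\delta_i\vu|^2+h^{\alpha-1}\Ov\vr^{\,\gamma-2}|\delta_i\vr|^2\Big)\le C,\\
&\iint\Big((\vr^k+\vr^{k-1})^{\gamma-2}|\delta_t\vr^k|^2+\vr^{k-1}|\delta_t\vu^k|^2\Big)\le Ch .
\end{aligned}
\end{equation}
The integrals, and the norms below, are taken over $(\Delta t,T+1)\times\Td$. The first time step contributes only $O(h)$ to the $L^1$ estimates that follow.

\subsection{Consistency}

\noindent\textbf{Jumps.}
By \eqref{dissip} and the Cauchy--Schwarz inequality, $\|\delta_i\vr\|_{L^1}\to0$. Next, $\delta_i\vm=\Ov\vr\,\delta_i\vu+\Ov\vu\,\delta_i\vr$. The first term tends to zero in $L^1$ by \eqref{dissip}. For the second,
\[
\|\Ov\vu\,\delta_i\vr\|_{L^1}^2\le2\|\delta_i\vr\|_{L^1}\|\Ov\vr|\Ov\vu|^2\|_{L^1},\qquad\Ov\vr|\Ov\vu|^2\le C\big(\Ov{\vr|\vu|^2}+\Ov\vr|\delta_i\vu|^2\big).
\]
The same argument applies to $\delta_t\vm^k=\vr^{k-1}\delta_t\vu^k+\vu^k\delta_t\vr^k$. Hence
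\begin{equation}\label{jumps}
\varpi(h):=h+\|\delta_tU_h\|_{L^1}+\sum_i\|\delta_iU_h\|_{L^1}\to0 .
\end{equation}

\noindent\textbf{Fluxes.}
For $f=\vr$ or $f=\vm$ we have
\[
\Ov f\,\Ov{u_i}=fu_i+\tfrac12\delta_i(fu_i)-\tfrac14\delta_if\,\delta_iu_i,\qquad|\Ov{u_i}|\,\delta_if=\delta_i(f|u_i|)+O\big(\Ov{|f|}\,|\delta_i\vu|\big).
\]
By \eqref{dissip} and the energy bound,
\[
\big\|\Ov{|f|}\,|\delta_i\vu|\big\|_{L^1}\le Ch^{(1-\alpha)/2},\qquad\|h^\beta\delta_i\vu\|_{L^1}\le Ch^{(1+\beta)/2}.
\]
Let $\mathbb F_i(U)=(m_i,\ \vm u_i+p(\vr)e_i)$ be the exact flux. We conclude that
\begin{equation}\label{flux}
\mathcal F_i=\mathbb F_i(U_h)+\delta_i\mathbf g_i+o(1)\quad\text{in }L^1,\qquad\|\mathbf g_i\|_{L^1}\le C .
\end{equation}

\noindent\textbf{Mollification.}
The term $\delta_i\mathbf g_i$ need not be small in $L^1$, since the energy may concentrate on the mesh scale. We remove it by averaging over the length $l=h\,\varpi(h)^{-1/2}$. Note that $l\to0$ and $h/l\to0$. Fix a smooth probability density $\kappa$ supported in $(0,1)\times B_1$, and put
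\[
f^l(t,x)=\iint f(t+l\tau,x+lz)\kappa(\tau,z)\D\tau\D z,\qquad A_h=\Big(U_h,\frac{\vm_h\otimes\vm_h}{\vr_h},P(\vr_h)\Big)^l .
\]
Then $A_h\in\cX$ by convexity. It has energy at most $E_h$, because only later times enter the average. By \eqref{jumps},
\[
\|U_h^l-U_h\|_{L^1(Q)}\le C(l/h)\varpi(h)\to0 .
\]

Let $S_if=\int_0^1f(\cdot-sh_ie_i)\D s$. In the sense of distributions, \eqref{scheme} says that
\[
\partial_tU_h+\sum_i\partial_i\Big(\sum_{k\ge1}\Delta t\ \delta_{t=t_k}\,S_i\mathcal F_i^k\Big)=0 .
\]
Mollify this identity. We then replace the sum over $k$ by a time integral, replace $S_i$ by the identity, and drop $\delta_i\mathbf g_i$. Each of these operations changes the mollified flux by at most $Ch/l$ in $L^1$. In view of \eqref{flux}, $A_h$ satisfies \eqref{cons} with $\|\mathbb G_h\|_{L^1}\to0$ and with initial datum $U_h^l(0)$. Testing \eqref{scheme} with a smooth function of $x$ over $(0,l)$ and using \eqref{flux} shows that $U_h^l(0)\to U_0$ weakly.

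\subsection{Convergence}

We have shown that $[U_h^l,E_h]$ is a stable and consistent approximation at vanishing distance from $[U_h,E_h]$. Theorems~\ref{T1} and~\ref{T2} give the following result.

\begin{Theorem}\label{T3}
Let $d\in\{2,3\}$, $1<\gamma<2$, $0<\alpha<1$ and $\beta>-1$, and let $U_0$ have finite energy. Any solutions of the scheme \eqref{scheme} satisfy
\[
\dist\big([\vr_h,\vm_h,E_h],\cD\big)\to0\quad\text{as }h\to0 .
\]
If $d=2$, or if $d=3$ and $\gamma\le5/3$, then
\[
\dist\big([\vr_h,\vm_h,E_h],\cW\big)\to0\quad\text{as }h\to0 .
\]
\end{Theorem}

The upper bound on $\beta$ imposed in \cite{FLM} is not needed. In that paper, persistent numerical oscillations are shown to exclude a classical solution. In the second case of Theorem~\ref{T3} they imply more: the Cauchy problem then has infinitely many admissible weak solutions, and some of them reproduce the computed oscillations in $L^1$.

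\section{Concluding remarks}\label{conc}

In the physical range of $\gamma$, the energy inequality and consistency alone force approximate solutions towards the admissible weak solutions of the given Cauchy problem. The $\mathcal K$-limits of \cite{FLM} are Young measures of sequences of such solutions.

The result has limitations. Convergence is to a set. We do not claim that a scheme selects one solution, and we obtain no rate. Admissibility is the global energy inequality, as in \cite{FLM}. The exact solutions constructed here need not be bounded or satisfy the local energy inequality, and the $L^1$ distance does not compare their energy concentrations with those of the approximation.

Finally, for $\gamma>1+2/d$ we have proved only Theorem~\ref{T1}. In that range, replacing a pressure defect by a kinetic stress raises the energy. Whether $\cW$ is then non-empty for every datum, and whether \eqref{main} holds, is not settled here.

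\end{document}
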